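\documentclass[10pt]{amsart}
\usepackage{amsmath,amscd,amssymb}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Arf}{\mathop{\mathrm{Arf}}\nolimits}
\newcommand{\map}{\mathrm{map}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}

\title{Homotopy associative finite $H$-spaces and parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that every simply connected homotopy associative finite $H$-space has the homotopy type of a closed parallelizable manifold.
The same holds in almost all dimensions if only the mod $2$ Pontryagin ring is associative.
Without any associativity, it holds when the cohomology has enough generators and the dimension is not of the form $2^i-2$.
The main tool is the action of the homotopy groups of the space of self-maps on the stable splittings of the top cell.
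\end{abstract}
\maketitle

\section{Introduction}

By a finite $H$-space we mean a connected $H$-space with the homotopy type of a finite complex.
Such a space $X$ satisfies Poincar\'e duality \cite{B1}, and its \emph{dimension} $d$ is the degree of its fundamental class.
One of the oldest questions of surgery theory asks whether $X$ must be homotopy equivalent to a closed smooth manifold; see \cite[\S1]{BKNP}.
The top cell of $X$ splits off stably \cite{BS}, and from this Browder \cite{B2} obtained a positive answer when $X$ is simply connected and $d\not\equiv2\pmod 4$.
For $d\equiv 2\pmod 4$ an Arf invariant remains.
The splitting alone does not make it vanish, since the top cell of Kervaire's non-smoothable $10$-manifold also splits off stably.

In this paper we study this Arf invariant.
Maruyama and \=Oshima \cite{MO} use the stable splitting of the top cell to compute $\pi_n\map_*(X,X)$ for Lie groups of rank $2$.
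We use the same two objects in the opposite direction.
Translation by a bottom sphere of $X$ is an element of $\pi_n(\map(X,X),1_X)$, and it acts on the stable splittings.
When the multiplication is associative, we find a splitting which is killed by this action, and we show that its Arf invariant is zero.

The earlier results closest to ours are the following.

(i) Bauer, Kitchloo, Notbohm and Pedersen \cite{BKNP} proved that every finite loop space is homotopy equivalent to a closed parallelizable manifold.
Their proof rests on the theory of $p$-compact groups, so it needs a classifying space.
A homotopy associative finite $H$-space need not have one \cite{Z}.

(ii) Pedersen \cite{P} smoothed many $H$-spaces obtained from Lie groups by mixing homotopy types.
Cappell and Weinberger \cite{CW} realized finite $H$-spaces with certain fundamental groups as topological manifolds.

We call $X$ \emph{stably associative} if $X_{(2)}$ has a multiplication for which the ring spectrum $\Sigma^\infty (X_{(2)})_+$ is homotopy associative.
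Homotopy associative $H$-spaces have this property, and so does $S^7$ (see \S3).
It is preserved by products, and we know of no simply connected finite $H$-space without it.
Our results are as follows.
\medskip

{\sc Theorem 1.}
{\it Every simply connected, stably associative finite $H$-space is homotopy equivalent to a closed smooth parallelizable manifold.
So is every homotopy associative finite $H$-space with torsion-free fundamental group.}
\medskip

Let $\alpha(k)$ be the number of ones in the binary expansion of $k$.
\medskip

{\sc Theorem 2.}
{\it Let $X$ be a simply connected finite $H$-space of dimension $d>0$ whose mod $2$ Pontryagin ring is associative.
Let $n>0$ be least with $H_n(X;\bZ_2)\ne0$.
If $\alpha(d+2n+2)\ge n+2$, then $X$ is homotopy equivalent to a closed smooth parallelizable manifold.}
\medskip

Here $n$ is $3$ or $7$ by a theorem of Jeanneret and Lin \cite{JL} (see also \cite[\S1]{J}).
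So Theorem~2 leaves out only $O((\log B)^8)$ of the dimensions below $B$.
The last result allows any multiplication.
\medskip

{\sc Theorem 3.}
{\it Let $X$ be a simply connected finite $H$-space of dimension $d$, and let $t$ be the largest power of $2$ dividing $d+2$.
Suppose that $d+2\ne t$ and that the algebra $H^*(X;\bZ_2)$ needs at least $2t(t+1)$ generators.
Then $X$ is homotopy equivalent to a closed smooth parallelizable manifold.}
\medskip

These theorems do not answer the question for all finite $H$-spaces.
A simply connected counterexample would have dimension $4k+2$ and would have to fail the hypotheses of all three.
We also do not treat torsion in the fundamental group, which \cite{BKNP} allows for loop spaces.

\section{Preliminaries}

Homology and cohomology have coefficients in $\bZ_2=\bZ/2$ unless others are shown.
We write $H$ for the mod $2$ Eilenberg--Mac\,Lane spectrum and $K_m$ for $K(\bZ_2,m)$.
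A pointed space and its suspension spectrum are denoted by the same symbol.
The Steenrod algebra acts on homology on the right, by $\langle z,c\theta\rangle=\langle\theta z,c\rangle$, and $\chi$ is its conjugation.

\begin{theorem}[\cite{Bo}, \cite{BS}, {\cite[\S6]{B1}}]\label{known}
Let $X$ be a finite $H$-space of dimension $d$.
\begin{enumerate}
\item As an algebra, $H^*(X)\cong\bigotimes_{i=1}^{\ell}\bZ_2[z_i]/(z_i^{2^{k_i}})$ with $k_i\ge1$, and $H^*(X;\mathbb Q)$ is exterior on generators of odd degree.
\item There is a stable map $S^d\to X_+$ of degree one.
\item No nonzero primitive element of even degree in $H_*(X)$ is the reduction of an integral class.
\end{enumerate}
\end{theorem}

By (2), Steenrod operations of positive degree with values in $H^d(X)$ vanish. Therefore
\begin{equation}\label{wu}
(z\cap[X])\,\theta=(\chi(\theta)z)\cap[X].
\end{equation}
A \emph{splitting} will mean a $2$-local stable map $\rho:S^d\to X_+$ of odd degree.

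\begin{theorem}[\cite{B3}, \cite{Bn}, {\cite[Chapter III]{B4}}]\label{brown}
Let $X$ be a simply connected finite $H$-space of dimension $d=2m$, with $m$ odd.
\begin{enumerate}
\item $\pi^s_{2m}(K_m)=\bZ_2$, and $\Sq^{m+1}\iota_m\neq0$ in the mapping cone of the generator.
\item For a splitting $\rho$, the function $q_\rho(y)=y\circ\rho\in\pi^s_{2m}(K_m)$ on $H^m(X)$ satisfies
$q_\rho(y+y')=q_\rho(y)+q_\rho(y')+\langle yy',[X]\rangle$.
\item Let $\rho$ be integral of degree one, and let $M\to X$ represent it, where $M$ is a closed framed manifold.
The surgery obstruction of this normal map is the sum of $\Arf(q_\rho)$ and the Kervaire invariant of $M$.
\end{enumerate}
\end{theorem}

The next proposition is Browder's argument \cite{B2}.

\begin{prop}\label{surgery}
A simply connected finite $H$-space $X$ of dimension $d$ is homotopy equivalent to a closed smooth parallelizable manifold in each of the following cases:
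\begin{enumerate}
\item $d\not\equiv2\pmod4$;
\item $d=6$ or $14$;
\item $d\equiv2\pmod 4$ and $\Arf(q_\rho)=0$ for some splitting $\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
If $d\le4$, then $X$ is a point or $S^3$ up to homotopy. So let $d\ge5$.
Take an integral splitting $\rho_1$ of degree one, and represent it by a map $M\to X$ from a connected closed framed manifold.
For odd $d$ there is no surgery obstruction.
For $d\equiv0\pmod4$ the obstruction vanishes, because $M$ is framed and $H^*(X;\mathbb Q)$ is exterior, so that both signatures are zero.
In case (2) a nonzero obstruction is removed by connected sum with a framed manifold of Kervaire invariant one.

In case (3), choose an odd $k$ such that $k\rho$ is integral, of degree $2l+1$ say.
Then $k\rho-2l\rho_1$ has degree one and gives the same function $q_\rho$, so we may use it in place of $\rho_1$.
The obstruction is now the Kervaire invariant of $M$.
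It is removed by connected sum with a second copy of $M$, mapped to a point.

In all cases surgery gives a stably parallelizable closed manifold homotopy equivalent to $X$.
By \cite{BK}, it is parallelizable if $d$ is even and its Euler characteristic is zero, or $d$ is odd and $\frac12\dim H^*(X)$ is even, or $d=7$.
The Euler characteristic is zero and $\dim H^*(X)$ is a power of $2$, by Theorem~\ref{known}\,(1).
If $\dim H^*(X)=2$, then $S^d_{(2)}$ is an $H$-space, so $d=7$ by \cite{A}.
\end{proof}

From now on $X$ is a simply connected finite $H$-space of dimension $d=2m$ with $m$ odd, and everything is localized at $2$.
Let $n>0$ be least with $H_n(X)\ne0$.
If $n>m$, then $H^m(X)=0$.
If $n=m$, then $H^*(X)$ is exterior on two generators of degree $m$.
The product of two maps $S^m\to X$ is then an equivalence $S^m\times S^m\to X$, so $d=6$ or $14$ by \cite{A}.
Proposition~\ref{surgery} covers both cases, and we assume
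\begin{equation}\label{nm}
n<m.
\end{equation}

Let $W$ be the fibre of $\chi(\Sq^{m+1}):H\to\Sigma^{m+1}H$.
It is a two-stage form of the Wu spectra of \cite{B3,Bn}.
For each spectrum $Z$ there is a natural exact sequence
\begin{equation}\label{les}
H_{k+1}(Z)\xrightarrow{\Sq^{m+1}}H_{k-m}(Z)\xrightarrow{\ \kappa\ }W_k(Z)\longrightarrow H_k(Z)\xrightarrow{\Sq^{m+1}}H_{k-m-1}(Z).
\end{equation}
The unit of $H$ lifts uniquely to $W$, so stable homotopy classes define classes in $W_*(Z)$.

\begin{lemma}\label{cone}
\begin{enumerate}
\item Let $g:Z\to Z'$ induce zero in homology, and let $C$ be its cofibre.
If $c\in H_{k+1}(C)$ and $c\,\Sq^{m+1}=0$, then $g_*f=0$ for every lift $f\in W_k(Z)$ of $\partial c\in H_k(Z)$.
\item The map $\pi^s_{2m}(K_m)\to W_{2m}(K_m)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Lift $c$ to $\tilde c\in W_{k+1}(C)$.
Then $f=\partial\tilde c+\kappa(b)$ for some $b$, and $g_*f=\kappa(g_*b)=0$.

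(2) Let $C$ be the mapping cone of the generator.
If the generator vanished in $W_{2m}(K_m)$, the unit of $W_{2m}(S^{2m})$ would lift to $W_{2m+1}(C)$.
This would give $c\in H_{2m+1}(C)$ with $\partial c\ne0$ and $c\,\Sq^{m+1}=0$.
But $\Sq^{m+1}\iota_m$ is zero on $K_m$ and nonzero on $C$, so it is the class of the attached cell, and $\langle\Sq^{m+1}\iota_m,c\rangle=1$.
\end{proof}

\section{$\Arf(q_\rho)$ for stably associative $X$}

In this section and the next, $X$ carries a multiplication $\mu$ whose Pontryagin ring $H_*(X)$ is associative.
Let $R$ be the spectrum $X_+$, with product $\mu$ and augmentation $\varepsilon:R\to S^0$.
We write $W_*(X)$ for $W_*(R)$.

\subsection{The element of $\pi_n(\map(X,X),1_X)$}

By the Hurewicz theorem there are $u:S^n\to X$ and $x\in H^n(X)$ with $\langle x,u\rangle=1$.
We also write $u$ for the homology class of this map, and for its stable class in $\pi_n(R)$, chosen so that $\varepsilon u=0$.
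The map
$$\phi=\mu\circ(u\times1):S^n\times X\to X$$
represents an element of $\pi_n(\map(X,X),1_X)$.
Its restriction to the stable summand $S^n\wedge X_+$ is left multiplication by $u$, which we denote by $h:\Sigma^nR\to R$.
Define $D:H^*(X)\to H^{*-n}(X)$ by $\phi^*y=1\times y+\iota_n\times Dy$.
This is a derivation, and it is dual to $h_*$.

For a primitive class $z\in H^*(X)$, naturality of the cap product gives
\begin{equation}\label{leibniz}
z\cap(bc)=(z\cap b)\,c+b\,(z\cap c)\qquad(b,c\in H_*(X)).
\end{equation}
The class $x$ is primitive for degree reasons, so
\begin{equation}\label{contract}
x\cap(uc)=c+u\,(x\cap c).
\end{equation}

\begin{lemma}\label{lagr}
We have $u^2=0$ in $H_*(X)$, and $L=\ker D\cap H^m(X)$ is its own orthogonal complement in $H^m(X)$.
\end{lemma}
\begin{proof}
The class $u^2$ is primitive, of even degree, and the reduction of an integral class.
It is zero by Theorem~\ref{known}\,(3), a statement which does not depend on the choice of $\mu$.
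Hence $h_*h_*=0$, and \eqref{contract} shows that $\ker h_*=\mathrm{im}\,h_*$.
Dually, $\ker D=\mathrm{im}\,D$.
Since $u[X]=0$, we have $\langle y\,Dz,[X]\rangle=\langle z\,Dy,[X]\rangle$.
Thus $(\mathrm{im}\,D)^\perp=\ker D$.
\end{proof}

Put $f_0=x\cap[X]\in H_{d-n}(X)$.
Then $uf_0=[X]$ by \eqref{contract}.
Also $f_0\Sq^{m+1}=0$, because $\Sq^{m+1}$ vanishes on $H^{m-n-1}(X)$.
We fix a lift $f\in W_{d-n}(X)$ of $f_0$.

\begin{prop}\label{criterion}
Let $\rho$ be a splitting.
If $h_*\rho=0$ and $h_*h_*f=0$ in $W_{d+n}(X)$, then $\Arf(q_\rho)=0$.
\end{prop}
\begin{proof}
Both $\rho$ and $h_*f$ lift $[X]$, so $\rho=h_*f+\kappa(w)$ for some $w\in H_m(X)$.
Applying $h_*$ gives $\kappa(uw)=0$ in $W_{d+n}(X)$.
In this degree $\kappa$ is injective by \eqref{les}, as $H_{d+n+1}(X)=0$.
So $uw=0$, and \eqref{contract} gives $w=u(x\cap w)$. Therefore
\begin{equation}\label{divisible}
\rho=h_*\big(f+\kappa(x\cap w)\big)\quad\text{in }W_d(X).
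\end{equation}

Let $y\in L$, regarded as a map $X\to K_m$.
Since $Dy=0$, the maps $y\circ\phi$ and $y\circ\mathrm{pr}_2$ from $S^n\times X$ to $K_m$ are homotopic.
The projection $\mathrm{pr}_2$ is zero on the stable summand $S^n\wedge X_+$.
Hence $y\circ h$ is zero as a stable map to the suspension spectrum of $K_m$.
By \eqref{divisible}, $y\circ\rho$ vanishes in $W_{2m}(K_m)$, and so $q_\rho(y)=0$ by Lemma~\ref{cone}\,(2).
By Lemma~\ref{lagr}, $q_\rho$ vanishes on a subspace of half the dimension of $H^m(X)$.
\end{proof}

\subsection{$h_*\rho$ and $h_*h_*f$}

In this subsection we prove Theorem~1. It rests on the following proposition.

\begin{prop}\label{assoc}
Suppose that the ring spectrum $R$ is homotopy associative.
\begin{enumerate}
\item There is a splitting $\rho$ with $u\rho=0$ in $\pi_{d+n}(R)$.
\item $h_*h_*f=0$ in $W_{d+n}(X)$.
\end{enumerate}
\end{prop}

We first deduce the theorem.
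Its first assertion follows from Propositions~\ref{surgery}, \ref{criterion} and \ref{assoc}.
For the second, let $X'$ be a homotopy associative finite $H$-space with $\pi_1(X')=\bZ^k$.
Multiplying $k$ generating loops and the covering projection gives an equivalence $T^k\times\widetilde{X'}\simeq X'$.
The universal cover $\widetilde{X'}$ is a homotopy associative $H$-space.
It is simply connected with finitely generated homology, hence finite, and the first assertion applies to it.

\medskip
\noindent{\it Proof of Proposition \ref{assoc} (1). }
Choose $\lambda:R\to S^d$ of degree one, and let $\omega\in H^d(X)$ be the top class.
The finite-dimensional Hopf algebra $H_*(X)$ is a Frobenius algebra with respect to the form $(b,c)\mapsto\langle\omega,bc\rangle$, by \cite{LS}.
So the adjoint $R\to F(R,S^d)$ of $\lambda\mu$ is a homology isomorphism of finite $2$-local spectra, and hence an equivalence.
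This is the duality of Browder and Spanier \cite{BS}.
It shows that
$$\Gamma:\pi_k(R)\to[R\wedge S^k,S^d],\qquad\Gamma(r)=\lambda\circ\mu\circ(1\wedge r),$$
is bijective for all $k$.
Define $\rho$ by $\Gamma(\rho)=\Sigma^d\varepsilon$.
Restriction along the unit of $R$ gives $\lambda\rho=1$, so $\rho$ is a splitting.
By associativity,
$$\Gamma(u\rho)=\Gamma(\rho)\circ\Sigma^d\big(\mu\circ(1\wedge u)\big)=\Sigma^d(\varepsilon\wedge\varepsilon u)=0.$$
Thus $u\rho=0$. \qed

\medskip
\noindent{\it Proof of Proposition \ref{assoc} (2). }
By associativity, $g=h\circ\Sigma^nh$ is left multiplication by $v=u^2\in\pi_{2n}(R)$.
Since $\varepsilon v=0$, we may regard $v$ as a stable map $S^{2n}\to X$.
It is zero in homology by Lemma~\ref{lagr}.
Let $C_v$ and $C$ be the cofibres of $v$ and $g$.
There is a map of cofibre sequences
$$
\begin{CD}
S^{2n}\wedge R@>v\wedge1>>X\wedge R@>>>C_v\wedge R\\
@| @VV\mu V @VV\bar\mu V\\
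S^{2n}\wedge R@>g>>R@>>>C.
\end{CD}
$$
Choose $\bar v\in H_{2n+1}(C_v)$ with $\partial\bar v\ne0$, and put $c=\bar\mu_*(\bar v\times f_0)$.
Then $\partial c$ is the $2n$-fold suspension of $f_0$.
For $i>0$, the class $b_i=\bar v\,\Sq^i$ lies in the reduced homology of $X$.
Since $f_0\Sq^{m+1}=0$, the Cartan formula and \eqref{wu} give
$$
c\,\Sq^{m+1}=\sum_{i=1}^{m+1}b_i\,(x_i\cap[X])\ \in H_{m+n}(X),\qquad x_i=\chi(\Sq^{m+1-i})x.
$$
Each $x_i$ is primitive, and $b_i[X]=0$.
So the $i$-th term equals $(x_i\cap b_i)[X]$ by \eqref{leibniz}.
Such a product is zero in degrees less than $d$, and $m+n<d$ by \eqref{nm}.
Hence $c\,\Sq^{m+1}=0$, and Lemma~\ref{cone}\,(1) gives $g_*f=0$. \qed

\medskip
Finally we check the example mentioned in the introduction.
For $S^7$ we have $R=S^0\vee S^7$ and $u^2=\beta u$ with $\beta\in\pi_7^s$.
Then $(uu)u=\beta^2u$ and $u(uu)=-\beta^2u$.
These agree, because $2\beta^2=0$ by graded commutativity.
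As $R\wedge R\wedge R$ is a wedge of spheres, $S^7$ is stably associative.

\section{$\Arf(q_\rho)$ for associative $H_*(X)$}

In this section we prove Theorem~2.
Proposition~\ref{assoc} is no longer available, and we replace it by a fact about the Steenrod algebra.
The use of the class $s^{-1}$ in its proof comes from the work of Lannes and Zarati \cite{LZ} on destabilization.

\begin{lemma}\label{steenrod}
Let $0\to N'\to N\to N''\to0$ be an exact sequence of left modules over the Steenrod algebra, with $N'$ and $N''$ unstable.
If $\alpha(M+n)\ge n+2$, then $\chi(\Sq^M)$ vanishes on $N^n$.
\end{lemma}

We derive Theorem~2 before proving the lemma.
Let $\rho$ be any splitting, and let $g:Z\to R$ be either of the maps
$$h\circ\Sigma^n\rho:S^{d+n}\to R,\qquad h\circ\Sigma^nh:\Sigma^{2n}R\to R.$$
Both are zero in homology, the first for degree reasons and the second by Lemma~\ref{lagr}.
Let $C$ be the cofibre of $g$.
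Put $N^j=H_{d+2n+1-j}(C)$, with the left action $\theta\cdot c=c\,\chi(\theta)$.
By \eqref{wu} and Poincar\'e duality there is an exact sequence of left modules
$$0\to\Sigma^{2n+1}H^*(X)\to N\to N''\to0.$$
Here $N''=\Sigma^n\bZ_2$ in the first case and $N''=H^*(X)$ in the second, so both ends are unstable.
We have $\alpha(m+1+n)=\alpha(d+2n+2)\ge n+2$.
Lemma~\ref{steenrod} therefore shows that $c\,\Sq^{m+1}=0$ for every $c\in N^n=H_{d+n+1}(C)$.
By Lemma~\ref{cone}\,(1), $g_*$ is zero on $W_{d+n}(Z)$.
Thus $h_*\rho=0$ and $h_*h_*f=0$, and Theorem~2 follows from Propositions~\ref{criterion} and \ref{surgery}.

\medskip
\noindent{\it Proof of Lemma \ref{steenrod}. }
We work in $s^{-1}\bZ_2[s,s_1,\dots,s_n]$, where all variables have degree one and $\Sq^js^{-1}=s^{j-1}$.
Put $\iota=s_1\cdots s_n$.
Recall that $\theta\iota=0$ exactly when $\theta$ is a sum of admissible monomials of excess greater than $n$.
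In that case $\theta$ kills every element of degree $n$ in an unstable module.

The total operation $\chi(\Sq)$ sends $s$ to $\xi=s+s^2+s^4+\cdots$, and similarly for each $s_i$.
From $\xi^2+\xi=s$ we get
$$\chi(\Sq)s^{-1}=\xi^{-1}=s^{-1}+\sum_{k\ge0}s^{2^k-1}.$$
So $\chi(\Sq)(s^{-1}\iota)$ has nonzero components only in degrees $p-1$, where $p$ is a sum of $n$ or $n+1$ powers of $2$.
Our hypothesis therefore gives
\begin{equation}\label{vanish}
\chi(\Sq^M)(s^{-1}\iota)=0.
\end{equation}

Expand $\chi(\Sq^M)$ in admissible monomials and group them by first factor:
$$\chi(\Sq^M)=\sum_k\Sq^k\theta_k,\qquad|\theta_k|=M-k.$$
The coefficient of $s^{-1}$ in \eqref{vanish} is $\chi(\Sq^M)\iota$, so this is zero.
Hence $k>n+|\theta_k|$ whenever $\theta_k\ne0$.
Now $\theta_k(s^{-1}\iota)-s^{-1}\theta_k\iota$ is a polynomial of degree less than $k$, so it is killed by $\Sq^k$.
Thus \eqref{vanish} reads
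$$\sum_k\sum_{i=0}^{k}s^{k-i-1}\,\Sq^i\theta_k\iota=0.$$
If $k$ were largest with $\theta_k\iota\ne0$, the coefficient of $s^{k-1}$ in this sum would be $\theta_k\iota$.
So $\theta_k\iota=0$ for all $k$.

Let $c\in N^n$.
Then $\theta_kc$ maps to zero in $N''$, so it lies in $N'$.
Its degree is less than $k$, and therefore $\Sq^k\theta_kc=0$. \qed

\section{$\Arf(q_\rho)$ when $H^*(X)$ has many generators}

In this section we prove Theorem~3.
The multiplication enters only through Theorem~\ref{known}.
Write $m+1=2^r(2k+1)$, so that $t=2^{r+1}$.
The hypothesis $d+2\ne t$ means that $k\ge1$.
Fix any splitting $\rho$.

\begin{prop}\label{product}
If $y\in H^m(X)$ is divisible by a product of $t(t+1)$ classes each of which has square zero, then $q_\rho(y)=0$.
\end{prop}

This implies Theorem~3 as follows.
The monomials $y=\prod z_i^{e_i}$ of degree $m$ form a basis of $H^m(X)$.
Each pairs nontrivially with exactly one other, namely $y^*=\prod z_i^{2^{k_i}-1-e_i}$.
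So the pairs $\{y,y^*\}$ form a symplectic basis, and
$$\Arf(q_\rho)=\sum_{\{y,y^*\}}q_\rho(y)\,q_\rho(y^*).$$
For each $i$, the class $z_i^{2^{k_i-1}}$ has square zero and occurs in exactly one of $y$ and $y^*$.
As $\ell\ge2t(t+1)$, Proposition~\ref{product} applies to $y$ or to $y^*$.
Hence $\Arf(q_\rho)=0$, and we conclude by Proposition~\ref{surgery}.

\subsection{$H^*(D_2Z)$}

For a spectrum $Z$, let $D_2Z=(Z\wedge Z)_{hC_2}$.
Let $e\in H^1(BC_2)$ be the generator.
For $z\in H^*(Z)$ and $j\ge|z|$, put $[j;z]=e^{j-|z|}(z\otimes z)\in H^{j+|z|}(D_2Z)$, where $z\otimes z$ is the equivariant square.
For $j>|z|$ the Nishida relations \cite{N} read
\begin{equation}\label{nishida}
\Sq^i[j;z]=\sum_{l\ge0}\binom{j-l}{i-2l}[\,j+i-l;\Sq^lz\,].
\end{equation}
Call a class \emph{hit} if it is a sum of values of Steenrod operations of positive degree.
The next lemma is a form of the decomposition of $\Sq^{m+1}$ which Brown and Peterson \cite{BP} used for $r=1$.

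\begin{lemma}\label{hit}
If $j+1=2^p(2k'+1)$ with $k'\ge1$, and $j-|z|\ge2^{p+1}$, then $[j;z]$ is hit.
\end{lemma}
\begin{proof}
We use induction on $p$.
Since $j-2^p=2^{p+1}k'-1$, the coefficient $\binom{j-2^p}{2^p}$ is odd.
By \eqref{nishida}, $\Sq^{2^p}[j-2^p;z]$ is the sum of $[j;z]$ and some of the classes $[j-l;\Sq^lz]$ with $1\le l\le2^{p-1}$.
For $p=0$ there are no such classes.
For $p>0$, let $2^{p'}$ be the largest power of $2$ dividing $l$, so that $p'<p$.
Then $j-l+1$ is an odd multiple of $2^{p'}$ and is larger than $2^{p'}$.
Moreover $(j-l)-|\Sq^lz|\ge2^{p+1}-2^p\ge2^{p'+1}$.
So these classes are hit by the induction hypothesis.
\end{proof}

\subsection{$\cN^\star(X)$}

Let $E=\tau_{\le t}(H\wedge H)$, a commutative ring spectrum on which $C_2$ acts by interchanging the factors.
Let $NH$ be the norm of $H$ from the trivial group to $C_2$, as in \cite{HHR}.
Define a ring $C_2$-spectrum $\cN$ by the homotopy pullback
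$$
\begin{CD}
\cN@>>>\widetilde{E}C_2\wedge NH\\
@VVV @VVV\\
F(EC_{2+},E)@>>>\widetilde{E}C_2\wedge F(EC_{2+},E).
\end{CD}
$$
This construction is modelled on the visible structures of Weiss \cite{W}.
The underlying spectrum of $\cN$ is $E$, its geometric fixed point spectrum is $H$, and there is a ring map $NH\to\cN$.

Let $\sigma$ be the sign representation and $a:S^0\to S^\sigma$ the inclusion.
By the cofibre sequence $C_{2+}\to S^0\to S^\sigma$, a class in $\cN^\star(X)$ is divisible by $a$ exactly when its underlying class in $E^*(X)$ is zero.

For $y\in H^b(X)$, with $C_2$ acting trivially on $X$, let $P(y)\in\cN^{b+b\sigma}(X)$ be the composite
$$X_+\xrightarrow{\ \Delta\ }N(X_+)\xrightarrow{\ Ny\ }S^{b+b\sigma}\wedge NH\longrightarrow S^{b+b\sigma}\wedge\cN.$$
The operation $P$ is natural.
It is multiplicative up to units, because the norm is symmetric monoidal.
It satisfies $P(y+y')=P(y)+P(y')+\mathrm{tr}(y\times y')$, where $y\times y'\in E^{2b}(X)$ maps to $yy'$ under $E\to H$.
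The underlying class of $P(y)$ is $y\times y$.

\medskip
\noindent{\it Proof of Proposition \ref{product}. }
As a ring, $E^*(X)=H^*(X)\otimes\pi_*E$.
If $z^2=0$, then $z\times z$ lies in the ideal $H^*(X)\otimes\pi_{>0}E$, whose $(t+1)$-st power is zero.
So $P$ sends a product of $t+1$ classes of square zero to a multiple of $a$.
Grouping the factors of $y$ into $t$ such products, we obtain
\begin{equation}\label{adiv}
P(y)=a^t\gamma,\qquad\gamma\in\cN^{m+(m-t)\sigma}(X).
\end{equation}

Put $G_j=\pi_{2m}^{C_2}(S^{m+j\sigma}\wedge\cN)$.
The geometric fixed point spectrum $\Sigma^mH$ has no homotopy in degrees $2m$ and $2m+1$.
Hence
$$G_j=\pi_{2m}\big((S^{m+j\sigma}\wedge E)_{hC_2}\big).$$
The fibre of $H\wedge H\to E$ is $t$-connected, so
$$G_j=\pi_{2m}\big(\Sigma^{m-j}D_2(\Sigma^jH)\big)\qquad(j\ge m-t).$$
In particular $G_m=\bZ_2$.
This group is detected by the bottom cohomology class $[m;\iota_m]$, and $\mathrm{tr}:\pi_0E\to G_m$ is an isomorphism.

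By naturality, $P(y')\circ\rho=\pi(q_\rho(y'))$ for all $y'\in H^m(X)$, where $\pi:\pi^s_{2m}(K_m)\to G_m$ is induced by $P(\iota_m)$.
We may assume that $H^m(X)\ne0$.
The sum formula for $P$ shows that $y'\mapsto P(y')\circ\rho$ is a quadratic refinement of the cup product form.
So it is not identically zero, and $\pi$ is an isomorphism.

By \eqref{adiv}, it remains to show that $a^t:G_{m-t}\to G_m$ is zero.
This homomorphism is induced by the map $\Sigma^tD_2(\Sigma^{m-t}H)\to D_2(\Sigma^mH)$.
Since $a$ acts on cohomology as the Euler class $e$, that map pulls $[m;\iota_m]$ back to the $t$-fold suspension of $[m;\iota_{m-t}]$.
The latter class is hit by Lemma~\ref{hit}, applied with $j=m$ and $p=r$.
A hit class vanishes on every spherical homology class.
Thus $a^tG_{m-t}=0$, and $q_\rho(y)=0$. \qed

\end{document}
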